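\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathbb B}
\newcommand{\PP}{\mathbb P}
\newcommand{\U}{\mathcal U}
\newcommand{\Comm}{\operatorname{Comm}}
\newcommand{\trdeg}{\operatorname{tr.deg}}

\begin{document}

\title[Geodesic foliations and Lascar's problem]
{Complex geodesic foliations and Lascar's categoricity problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Y$ be a compact quotient of the complex $2$-ball. We prove that the
second order differential equation of the complex geodesics of $Y$ is strongly
minimal and geometrically trivial, and that it fails to be
$\aleph_0$-categorical exactly when $Y$ is arithmetic and has an algebraic
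geodesic. This decides the order two case of Lascar's categoricity problem,
whose answer was known to be positive in order one and negative in order three.

We write down one such equation over $\mathbb Q(t)$ and determine all algebraic
relations between its transcendental solutions. Foliations on quotients of the
polydisc provide counterexamples in every order $\ge4$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{S:intro}

Let $N$ be a smooth irreducible complex algebraic variety of dimension
$n+1\ge2$. By a {\it differential equation of order $n$} on $N$ we mean a
regular function $x$ together with a regular vector field $v$ such that
$v(x)=1$. A {\it solution} in a differential field $K\supset\C(t)$, $t'=1$, is
a point $w\in N(K)$ satisfying
$$x(w)=t\quad\text{and}\quad w'=v(w).$$
For an equation $y''=F(t,y,y')$, one takes an open subset of $\C^3$ and
$v=\partial_x+p\,\partial_y+F(x,y,p)\,\partial_p$. A solution is {\it algebraic}
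if its coordinates are algebraic over $\C(t)$, and {\it transcendental}
otherwise. Two solutions are {\it interalgebraic} if the fields they generate
over $\C(t)$ have the same algebraic closure.

Fix a sufficiently saturated differentially closed field $\U\supset\C(t)$
(see \cite{Marker}) and let $X$ be the set of solutions in $\U$. Let
$k=k_0(t)$, where $k_0\subset\C$ is a finitely generated field of definition of
the equation. The set $X$ is {\it strongly minimal} if it is infinite and each
of its definable subsets is finite or cofinite. A strongly minimal set $X$ is
\begin{itemize}
\item {\it geometrically trivial} if, for all $w_1,\ldots,w_m\in X$, a solution
algebraic over $\C(t)(w_1,\ldots,w_m)$ is algebraic over some $\C(t)(w_i)$;
\item {\it $\aleph_0$-categorical} if, for all $w_1,\ldots,w_m\in X$, only
finitely many solutions are algebraic over $k(w_1,\ldots,w_m)$.
\end{itemize}
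By the Ryll-Nardzewski Theorem, the second condition expresses the
$\aleph_0$-categoricity of the structure induced on $X$. It is unchanged when
finitely many parameters are added to $k$.

Lascar asked whether every strongly minimal set orthogonal to the constants is
$\aleph_0$-categorical. Manin kernels are not, and the question then became
whether {\it geometrically trivial strongly minimal sets are
$\aleph_0$-categorical}; see \cite{FS} for the history. The answer is positive
in order $1$. This was proved by Hrushovski over the constants and by Freitag
and Moosa \cite{FM} in general, by means of Jouanolou's theorem on invariant
hypersurfaces. It is negative in order $3$: Freitag and Scanlon \cite{FS} showed
that the equation of the $j$-function is a counterexample, and Casale, Freitag
and Nagloo \cite{CFN} extended this to other arithmetic Fuchsian groups.

These works leave order $2$ undecided. The results we have found in the
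literature for this order concern particular families, such as the Painlev\'e
equations \cite{NP,EN}, and they are all positive. We show that the answer is
negative by proving the

\begin{thm}\label{T:Main}
The differential equation
\begin{equation}\label{E:main}
\begin{split}
\frac52\,y''={}&\frac{t(t-1)}{y(y-1)(y-t)}\,y'^3
+\left(\frac2y+\frac2{y-1}-\frac1{y-t}\right)y'^2\\
&-\left(\frac2t+\frac2{t-1}+\frac1{y-t}\right)y'
+\frac{y(y-1)}{t(t-1)(y-t)}
\end{split}
\end{equation}
defines a strongly minimal and geometrically trivial set which is not
$\aleph_0$-categorical. More precisely:
\begin{itemize}
\item it has infinitely many solutions algebraic over $\mathbb Q(t)$;
\item if $y_1,\ldots,y_m$ are transcendental solutions, then
$y_1,y_1',\ldots,y_m,y_m'$ are algebraically dependent over $\C(t)$ if, and only
if, for some $i\ne j$,
$$y_j\in\left\{y_i,\ \frac t{y_i},\ \frac{y_i-t}{y_i-1},\
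\frac{t(y_i-1)}{y_i-t}\right\}.$$
\end{itemize}
\end{thm}

Among the algebraic solutions are $1-t$, $1/t$ and $\sqrt t$. The mechanism is
not that of \cite{FS}. There, each solution has infinitely many Hecke
translates. Here, a transcendental solution is interalgebraic with exactly four
solutions, and categoricity fails because of the algebraic ones. Linear
equations and Manin kernels may also have infinitely many algebraic solutions,
but these come from a group law, which triviality forbids.

It was asked in \cite{CFN} whether all counterexamples are nonorthogonal to
Schwarzian equations of arithmetic Fuchsian groups. Ours is not, since
nonorthogonal strongly minimal sets have the same order. We also obtain the

\begin{cor}\label{C:closure}
All solutions of (\ref{E:main}) in the differential closure of $\C(t)$ are
algebraic.
\end{cor}

Equation (\ref{E:main}) belongs to a geometric family. Let $\B\subset\PP^2$ be
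the unit ball, $\Gamma\subset PU(2,1)$ a cocompact lattice, possibly with
torsion, and $q:\B\to Y=\Gamma\backslash\B$ the quotient map. The {\it complex
geodesics} of the projective surface $Y$ are the images of the discs
$\ell\cap\B$, where $\ell$ is a line. Choose a non constant rational function
$x$ on $Y$, and a dense Zariski open subset $Y^\circ$ over which $q$ is
unramified, $x$ is regular and $dx\neq0$. The complex geodesics, parametrized by
$x$, are the solutions of an equation of order $2$ on
$$N=\{\xi\in TY^\circ\ ;\ dx(\xi)=1\},$$
which we call the {\it geodesic equation} of $(Y,x)$.

\begin{thm}\label{T:Ball}
Assume that the general fibres of $x$ are irreducible. Then the geodesic
equation of $(Y,x)$ defines a strongly minimal and geometrically trivial set
$X$, and the following conditions are equivalent:
\begin{enumerate}
\item $X$ is not $\aleph_0$-categorical;
\item $X$ contains infinitely many algebraic solutions;
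\item $\Gamma$ is arithmetic and some complex geodesic of $Y$ is an algebraic
curve.
\end{enumerate}
\end{thm}

The implication $(2)\Rightarrow(3)$ rests on the arithmeticity theorem of Bader,
Fisher, Miller and Stover \cite{BFMS} and of Baldi and Ullmo \cite{BU}. It is
not needed for Theorem \ref{T:Main}.

Replacing the ball by a polydisc, and this time exploiting Hecke
correspondences as in \cite{FS}, we cover the remaining orders and arrive at the

\begin{thm}\label{T:Orders}
There exists a geometrically trivial strongly minimal set of order $n$ which is
not $\aleph_0$-categorical if, and only if, $n\ge2$.
\end{thm}

Our method has a parallel in the work of Cerveau, Lins Neto, Loray, Pereira and
Touzet on Godbillon-Vey sequences \cite[\S3]{CLLPT}. They consider the foliation
defined by all the $1$-forms of such a sequence. From the transversal vector
fields dual to these forms they extract a finite dimensional Lie algebra over
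the field of first integrals, and they conclude with Tits' description of
subalgebras of codimension one. We carry out a similar construction on the Zariski
closure of a tuple of solutions, where the field of first integrals is $\C$.
Maurer-Cartan forms replace the Godbillon-Vey sequence, and Goursat's Lemma
replaces the result of Tits.

The same use of Maurer-Cartan forms underlies the differential approach to
Ax-Schanuel theorems of Bl\'azquez-Sanz, Casale, Freitag and Nagloo \cite{BCFN}.
Our intermediate Proposition \ref{P:independence} is a version of their results
and of those of Mok, Pila and Tsimerman \cite{MPT}, and we include a direct
proof of the form that we need. Our contribution is the choice of the equations
and the three theorems above.

\section{Background and first reductions}\label{S:background}

\subsection{A criterion for strong minimality \cite{FS,Marker}}

The following lemma is an elementary form of the argument with Morley sequences
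used in \cite{FS}.

\begin{lem}\label{L:criterion}
Let $(N,x,v)$ be an equation of order $n$ such that the general fibres of $x$
are irreducible. Assume that
\begin{equation}\tag{$*$}
\trdeg_{\C(t)}\C(t)(w_1,\ldots,w_m)=mn
\end{equation}
whenever $w_1,\ldots,w_m\in X$ are transcendental and no two of them are
interalgebraic. Then $X$ is strongly minimal and geometrically trivial.
\end{lem}

\begin{proof}
Let $L\subset\U$ be an algebraically closed differential field containing
$\C(t)$ and having the cardinality of $\C$. We claim that every solution $w$ has
transcendence degree $0$ or $n$ over $L$. Suppose that this degree is $e$, with
$0<e<n$. The locus $V$ of $w$ over $L$ is defined over a field of finite
transcendence degree $c$ over $\C(t)$. The field $L(w)$ is stable under the
derivation, and the fraction field of its $m$-th tensor power over $L$ embeds in
$\U$. We get solutions $w_1,\ldots,w_m$ which are independent generic points of
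$V$ over $L$. They are transcendental and no two are interalgebraic. Hence
$mn\le c+me$ for all $m$, which is absurd.

The fibre $S=x^{-1}(t)$ is an irreducible variety of dimension $n$ over $L$, and
$v$ extends the derivation of $L$ to $L(S)$. Thus $X$ has a point outside
$N(L)$, and is infinite. By quantifier elimination, an $L$-definable subset of
$X$ is the trace of a constructible subset of $S$ defined over $L$. Either this
subset of $X$ or its complement lies in a proper subvariety of $S$. By the
claim it is then contained in $N(L)$, and by saturation it is finite. So $X$ is
strongly minimal.

Finally, let $w$ be a transcendental solution algebraic over
$\C(t)(w_1,\ldots,w_m)$. Discard the algebraic $w_i$ and keep one in each
interalgebraicity class. By $(*)$, $w$ is interalgebraic with one of those that
remain.
\end{proof}

\begin{remark}\label{R:countable}\rm
A complex subvariety of a $k_0$-variety which is not defined over
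$\overline{k_0}$ has uncountably many conjugates under $\operatorname{Aut}(\C/k_0)$.
Therefore, if a countable family of subvarieties is stable under this group,
all its members are defined over $\overline{k_0}$.
\end{remark}

\subsection{Lattices and Hecke correspondences \cite{Morris}}\label{S:lattices}

Until the end of section \ref{S:Lie}, $\B$ is the unit ball of
$\C^r\subset\PP^r$ and $D$ is the product of $d$ copies of $\B$, where
$$r=2,\ d=1\qquad\text{or}\qquad r=1,\ d\ge2.$$
We set $G=SL(r+1,\C)^d$, with Lie algebra $\mathfrak g$. We fix a torsion free
cocompact lattice $\Gamma\subset SU(r,1)^d$ which is irreducible, i.e. has dense
image in every proper subproduct. The quotient $q:D\to Y=\Gamma\backslash D$ is
a projective manifold. We shall use the following classical facts.
\begin{itemize}
\item $\Gamma$ projects injectively to each factor. Indeed, the kernel is
discrete and is normalized by a dense subgroup of the product of the other
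factors; it is thus central, hence finite, hence trivial.
\item Subgroups of finite index in $\Gamma$ are Zariski dense in $G$ (Borel).
\item Every isomorphism between two such subgroups is induced by an isometry of
$D$ (Mostow \cite{Mostow}). An isometry permutes the factors of $D$, and is
holomorphic or antiholomorphic on each of them.
\end{itemize}

Let $\Comm(\Gamma)$ be the group of holomorphic automorphisms $s$ of $D$ such
that $s\Gamma s^{-1}$ and $\Gamma$ are commensurable in $\operatorname{Aut}(D)$.
It is countable. When $\Gamma$ is arithmetic, its intersection with $PU(r,1)^d$
is dense in that group. For $s\in\Comm(\Gamma)$, the {\it Hecke correspondence}
$$T_s=\{(q(b),q(s\cdot b))\ ;\ b\in D\}\subset Y\times Y$$
is an irreducible subvariety, finite over both factors.

\subsection{Transversely homogeneous equations}\label{S:homogeneous}

Consider the suspension $E=\Gamma\backslash(D\times G)$, where $\Gamma$ acts on
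$G$ on the left. It is the fibre product of the bundles of unimodular frames of
$d$ flat vector bundles on $Y$. By GAGA, these bundles and their connections are
algebraic. Hence $E$ is an algebraic principal $G$-bundle and the
$\mathfrak g$-valued form $\theta=g^{-1}dg$ is algebraic on $E$. It satisfies
\begin{equation}\label{E:MC}
d\theta(\xi,\eta)+[\theta(\xi),\theta(\eta)]=0.
\end{equation}
On a factor $sl(2,\C)$, these are the relations of a projective triple, that is,
of a Godbillon-Vey sequence of length $\le3$ (see \cite[\S2.2]{CLLPT}).

An equation $(N,x,v)$ of order $n$ will be called {\it transversely homogeneous}
over $Y$ if there are an algebraic subgroup $H\subset G$ of codimension $n$ and
a morphism
$$\varphi:N\to E/H=\Gamma\backslash(D\times G/H)$$
whose $G/H$-component is locally constant along the leaves of $v$. We then have
a projection $N\to Y$ and a principal $H$-bundle $M=N\times_{E/H}E$ over $N$, to
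which we pull $\theta$ back. If $w$ is a germ of holomorphic solution, we can
write $\varphi(w(t))=[b(t),gH]$ with $g$ constant. The curve
\begin{equation}\label{E:lift}
t\mapsto\big(w(t),[b(t),g]\big)
\end{equation}
is a lift of $w$ to $M$ along which $\theta$ vanishes.

\subsection{Equivariant maps to the ball \cite{DO}}

The next lemma is well known. We prove it with a plurisubharmonic function of
the kind used by Diederich and Ohsawa.

\begin{lem}\label{L:rigidity}
Let $\widehat Z\to\overline Z$ be a connected Galois covering, with group
$\Delta$, of a compact complex manifold. Let $f_1,f_2:\widehat Z\to\B$ be
equivariant for the same homomorphism $\Delta\to PU(r,1)$. If $f_1$ is
holomorphic and non constant, and $f_2$ is holomorphic or antiholomorphic, then
$f_1=f_2$.
\end{lem}

\begin{proof}
The function
$$\psi(z,w)=\log\frac{|1-\langle z,w\rangle|^2}{(1-|z|^2)(1-|w|^2)}$$
on $\B\times\B$ is invariant under $PU(r,1)$. So $\psi(f_1,f_2)$ is a function
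on $\overline Z$.

If $f_2$ is antiholomorphic, then $1-\langle f_1,f_2\rangle$ is holomorphic and
does not vanish. The functions $-\log(1-|f_i|^2)$ are plurisubharmonic, and the
first one is not pluriharmonic. Thus $\psi(f_1,f_2)$ is plurisubharmonic and non
constant on a compact manifold, which is impossible.

So $f_2$ is holomorphic. The Levi form of $\psi$ at $(0,w)$, evaluated on a
vector $(\xi,\eta)$, equals
$$|\xi|^2-2\operatorname{Re}\langle\xi,\eta\rangle+\frac{|\eta|^2}{1-|w|^2}
+\frac{|\langle\eta,w\rangle|^2}{(1-|w|^2)^2}\ \ge\ |\xi-\eta|^2+|w|^2|\eta|^2.$$
By invariance, $\psi$ is plurisubharmonic, and strictly so off the diagonal.
Hence $\psi(f_1,f_2)$ is constant, and $f_1=f_2$ wherever $df_1\neq0$. These
points are dense.
\end{proof}

\section{The Lie algebra of a Zariski dense leaf}\label{S:Lie}

We begin with the counterpart of the construction of \cite[\S3]{CLLPT}; compare
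\cite{BCFN}.

\begin{lem}\label{L:Lie}
Let $Z$ be a smooth irreducible algebraic variety, and $\theta$ a regular
$1$-form on $Z$ of constant rank, with values in a finite dimensional Lie
algebra $\mathfrak a$, satisfying (\ref{E:MC}). Assume that $\theta$ vanishes
along a Zariski dense germ of holomorphic curve. Then
$\mathfrak l=\theta(T_zZ)$ does not depend on $z\in Z$, and is a Lie subalgebra
of $\mathfrak a$.
\end{lem}

\begin{proof}
By (\ref{E:MC}), $\ker\theta$ is a foliation. It has a Zariski dense leaf, so
its field of rational first integrals is $\C$. If $\xi$ is a local vector field
with $\theta(\xi)=0$, then $L_\xi\theta=i_\xi d\theta=0$. The flow of $\xi$
therefore preserves $\theta$, and the morphism $z\mapsto\theta(T_zZ)$ to a
Grassmannian of $\mathfrak a$ is constant along the leaves. Its coordinates are
first integrals, so it is constant.

For $a\in\mathfrak l$, choose a local vector field $\xi_a$ with
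$\theta(\xi_a)=a$. Modulo $\ker\theta$, these are the transversal vector fields
dual to $\theta$. Since $a$ and $b$ are constant, (\ref{E:MC}) gives
$[a,b]=\theta([\xi_a,\xi_b])\in\mathfrak l$.
\end{proof}

\begin{lem}[Goursat]\label{L:Goursat}
Let $\mathfrak s$ be a simple Lie algebra, and $\mathfrak l$ a proper subalgebra
of a finite power of $\mathfrak s$ which maps onto each factor. Then the
projection of $\mathfrak l$ to some pair of factors is the graph of an
automorphism of $\mathfrak s$.
\end{lem}

\begin{proof}
Take a minimal set $I$ of indices such that the projection $\mathfrak l_I$ is
different from $\mathfrak s^I$, and let $i\in I$. The kernel of the surjection
$\mathfrak l_I\to\mathfrak s^{I\setminus\{i\}}$ is a proper ideal of the $i$-th
factor, hence is zero. So $\mathfrak l_I$ is the graph of a surjective
homomorphism $\mathfrak s^{I\setminus\{i\}}\to\mathfrak s$, and such a
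homomorphism factors through one of the projections.
\end{proof}

\begin{prop}\label{P:independence}
Let $(N,x,v)$ be an equation of order $n$, transversely homogeneous over $Y$.
Let $w_1,\ldots,w_m$ be germs of holomorphic solutions at $t_0\in\C$, with
projections $p_1,\ldots,p_m$ to $Y$. Assume that each $p_i$ is Zariski dense in
$Y$, and that no $(p_i,p_j)$, $i\neq j$, is contained in a Hecke correspondence.
Then the Zariski closure of $(w_1,\ldots,w_m)$ in $N^m$ has dimension $mn+1$.
\end{prop}

\begin{proof}
Lift each $w_i$ to $M$ as in (\ref{E:lift}). We obtain a germ of curve
$\Lambda$ in $M^m$, whose Zariski closure is irreducible. Let $Z$ be a smooth
dense open subset of this closure on which the $\mathfrak g^m$-valued form
$(\theta_1,\ldots,\theta_m)$ has constant rank. After moving $t_0$, we have
$\Lambda\subset Z$. Lemma \ref{L:Lie} provides a subalgebra
$\mathfrak l\subset\mathfrak g^m$, and $\dim Z\ge\dim\mathfrak l+1$ because the
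tangent to $\Lambda$ lies in the kernel of the form.

It is enough to prove that $\mathfrak l=\mathfrak g^m$. Indeed, the image of $Z$
in $N^m$ then has dimension at least
$$m\dim G+1-m\dim H=mn+1,$$
and it is contained in the variety $\{x_1=\cdots=x_m\}$, which has this
dimension.

\smallskip
{\bf First step: the monodromy.} Let $\overline Z$ be a smooth projective
compactification of $Z$ to which the map $Z\to Y^m$ extends. Let $\widehat Z$ be
a connected component of the pull-back to $\overline Z$ of the covering
$D^m\to Y^m$. Let $\Delta\subset\Gamma^m$ be its stabilizer, and
$\Delta_i\subset\Gamma$ the $i$-th projection of $\Delta$. We have equivariant
holomorphic maps $b_i:\widehat Z\to D$. As $p_i$ is Zariski dense, $b_i$ is
generically submersive. The image of $\overline Z$ in $\Delta_i\backslash D$ is
then a compact analytic subset of full dimension. So $\Delta_i\backslash D$ is
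compact and $\Delta_i$ has finite index in $\Gamma$.

The preimage $\widetilde Z\subset\widehat Z$ of $Z$ is connected. It carries an
equivariant map $g:\widetilde Z\to G^m$ such that $g^{-1}dg$ takes its values in
$\mathfrak l$. The image of $g$ therefore lies in a single coset $g_0L$, where
$L$ is the connected Lie subgroup with Lie algebra $\mathfrak l$. By
equivariance,
$$\Delta\subset L':=g_0Lg_0^{-1}.$$
Let $\mathfrak l'$ be the Lie algebra of $L'$. Its $i$-th projection is
normalized by the Zariski dense group $\Delta_i$, and so is an ideal of
$\mathfrak g$. The corresponding subgroup is a product of factors of $G$ and
contains $\Delta_i$. Thus $\mathfrak l'$ maps onto each copy of $\mathfrak g$.

\smallskip
{\bf Second step: proper subalgebras.} Suppose that
$\mathfrak l'\neq\mathfrak g^m$. Index the simple factors of $\mathfrak g^m$ by
pairs $(i,\alpha)$ with $i\le m$ and $\alpha\le d$. By Lemma \ref{L:Goursat},
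the projection of $\mathfrak l'$ to two factors $(i,\alpha)$ and $(j,\beta)$ is
the graph of an automorphism. By the first step, $i\neq j$. This automorphism
integrates to an automorphism $\sigma$ of $SL(r+1,\C)$, and
$$\delta_{j,\beta}=\sigma(\delta_{i,\alpha})\quad\text{for all }\delta\in\Delta.$$
Since $\Gamma$ projects injectively to each factor, $\delta_i\mapsto\delta_j$ is
a well defined isomorphism $\Delta_i\to\Delta_j$. By Mostow rigidity, it is
induced by an isometry $s$ of $D$.

Now $b_j$ and $s\circ b_i$ are equivariant for the same homomorphism. Each
component of $b_j$ is holomorphic and non constant, and each component of
$s\circ b_i$ is holomorphic or antiholomorphic. Lemma \ref{L:rigidity} gives
$b_j=s\circ b_i$. In particular $s$ is holomorphic, so $s\in\Comm(\Gamma)$, and
$(p_i,p_j)$ lies in $T_s$. This contradicts our assumption.
\end{proof}

We now pass from germs to solutions in $\U$.

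\begin{cor}\label{C:independence}
Let $(N,x,v)$ be as above and assume that:
\begin{enumerate}
\item[(a)] the leaves of $v$ whose projection is not Zariski dense in $Y$ are
algebraic curves, and there are at most countably many of them;
\item[(b)] every solution is algebraic over the differential field generated
over $\C(t)$ by its projection to $Y$.
\end{enumerate}
Then $(*)$ holds. Moreover, if two transcendental solutions are interalgebraic,
their projections form a generic point over $\C$ of some $T_s$.
\end{cor}

\begin{proof}
Let $w_1,\ldots,w_m\in X$ be transcendental, with projections $p_i$, and suppose
that no $(p_i,p_j)$, $i\ne j$, lies on a Hecke correspondence. Let
$V\subset N^m$ be the locus of $(w_1,\ldots,w_m)$ over $\C$. It is contained in
$\{x_1=\cdots=x_m\}$, and its ideal is stable under $(v,\ldots,v)$. Its image in
each factor has dimension $\ge2$. Hence $V$ is contained neither in the preimage
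of one of the leaves of (a), nor in the preimage of a $T_s$. Choose a complex
point of $V$ outside these countably many subvarieties. The integral curve of
$(v,\ldots,v)$ through this point stays in $V$ and satisfies the assumptions of
Proposition \ref{P:independence}. So $\dim V=mn+1$, that is,
$$\trdeg_{\C(t)}\C(t)(w_1,\ldots,w_m)=mn.$$

If $(p_i,p_j)\in T_s$, then $w_i$ and $w_j$ are interalgebraic by (b). This
proves $(*)$. Conversely, the case $m=2$ shows that the projections of two
interalgebraic transcendental solutions lie on some $T_s$. The case $m=1$ shows
that each of them is generic in $Y$, so that the pair is generic in $T_s$.
\end{proof}

\section{Proof of Theorem \ref{T:Ball}}\label{S:ball}

Here $\Gamma\subset PU(2,1)$ is any cocompact lattice and
$Y=\Gamma\backslash\B$. Call a line $\ell$ meeting $\B$ {\it closed} if its
stabilizer in $\Gamma$ acts cocompactly on $\ell\cap\B$. This depends only on
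the commensurability class of $\Gamma$.

\begin{lem}\label{L:closed}
A line $\ell$ is closed if, and only if, $q$ maps some non empty open subset of
$\ell\cap\B$ into an algebraic curve. There are at most countably many closed
lines. If $\Gamma$ is arithmetic and there is one closed line, then the closed
lines are dense among the lines meeting $\B$.
\end{lem}

\begin{proof}
If $\ell$ is closed, then $q(\ell\cap\B)$ is the holomorphic image of a compact
Riemann surface, hence an algebraic curve. Conversely, if an open subset of
$\ell\cap\B$ is mapped into an algebraic curve $C$, then $\ell\cap\B$ is an
irreducible component of $q^{-1}(C)$. Its translates by $\Gamma$ thus form a
locally finite family. Only finitely many of them meet a compact fundamental
set for $\Gamma$, and so $\ell$ is closed.

The stabilizer of a closed line contains an element acting hyperbolically on the
disc $\ell\cap\B$. This element has exactly two fixed points on $\partial\B$,
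and they span $\ell$. Countability follows. For the last assertion, the
commensurator of $\Gamma$ permutes the closed lines and is dense in $PU(2,1)$,
which acts transitively on the lines meeting $\B$.
\end{proof}

\begin{lem}\label{L:Gammax}
The group $\Gamma_x=\{s\in PU(2,1)\ ;\ x\circ q\circ s=x\circ q\}$ contains
$\Gamma$ with finite index.
\end{lem}

\begin{proof}
It is a closed subgroup containing $\Gamma$. Its Lie algebra is normalized by
$\Gamma$, and is therefore an ideal of $su(2,1)$ by Borel density. As $x$ is non
constant, this ideal is zero. So $\Gamma_x$ is discrete and contains a lattice.
\end{proof}

Set $Y_x=\Gamma_x\backslash\B$. The natural morphism $Y\to Y_x$ is finite, of
degree $[\Gamma_x:\Gamma]$. All algebraic relations are described by the

\begin{prop}\label{P:ball}
The geodesic equation of $(Y,x)$ satisfies $(*)$. Two interalgebraic
transcendental solutions have the same image in $Y_x$.
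\end{prop}

\begin{proof}
By Selberg's Lemma, the preimage of $\Gamma$ in $SU(2,1)$ has a torsion free
normal subgroup $\Gamma_0$ of finite index. Let $Y_0=\Gamma_0\backslash\B$. The
projective threefold
$$\PP(TY_0)=\Gamma_0\backslash\{(b,\ell)\ ;\ b\in\ell\cap\B\}$$
carries the holomorphic foliation $\{\ell=\text{constant}\}$, which is algebraic
by GAGA. The variety $N_0=N\times_YY_0$ is a finite \'etale covering of $N$, and
is a Zariski open subset of $\PP(TY_0)$. The lift of $v$ to $N_0$ is the vector
field tangent to this foliation normalized by $v(x)=1$. In particular, $v$ is
indeed algebraic.

Let $H\subset SL(3,\C)$ be the stabilizer of a line; it has codimension $2$. Let
$E$ be the suspension attached to $\Gamma_0$. The inclusion
$\PP(TY_0)\subset E/H$ is a holomorphic map between projective varieties, and it
makes the equation on $N_0$ transversely homogeneous over $Y_0$. Condition (a)
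of Corollary \ref{C:independence} follows from Lemma \ref{L:closed}. Condition
(b) holds because a solution with projection $p$ is the tangent vector $(p,p')$.

Every solution on $N$ lifts to a solution on $N_0$, whose coordinates are
algebraic over those of the first. So $(*)$ passes from $N_0$ to $N$. If two
transcendental solutions are interalgebraic, their lifts project to a generic
point $(p_1,p_2)$ of some $T_s\subset Y_0\times Y_0$. Since $x(p_1)=t=x(p_2)$,
the two pull-backs of $x$ agree on $T_s$. This means that $s\in\Gamma_x$, and so
$p_1$ and $p_2$ have the same image in $Y_x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Ball}]
The general fibres of $x$ on $N$ are affine line bundles over irreducible
curves. By Proposition \ref{P:ball} and Lemma \ref{L:criterion}, $X$ is strongly
minimal and geometrically trivial.

The algebraic solutions are the points lying above $x=t$ on the algebraic leaves
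of $v$. Each algebraic leaf gives a finite and non zero number of them. These
leaves come from closed lines, so there are at most countably many. By Remark
\ref{R:countable}, all algebraic solutions are algebraic over $k=k_0(t)$. This
gives $(2)\Rightarrow(1)$.

By Proposition \ref{P:ball}, a transcendental solution is interalgebraic with at
most $[\Gamma_x:\Gamma]$ solutions. Hence at most $m[\Gamma_x:\Gamma]$
transcendental solutions are algebraic over $\C(t)(w_1,\ldots,w_m)$. This gives
$(1)\Rightarrow(2)$.

Under $(3)$, Lemma \ref{L:closed} shows that the union of the algebraic leaves
is dense in $N$, whence $(2)$. Under $(2)$, the surface $Y_0$ contains
infinitely many compact totally geodesic complex curves. By \cite{BFMS} or
\cite{BU}, a finite volume quotient of the $2$-ball with this property is
arithmetic, whence $(3)$.
\end{proof}

\section{Proof of Theorem \ref{T:Main}}\label{S:main}

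\subsection{The lattice \cite{DM,YY}}

Let
$$U=\{(x,y)\in\C^2\ ;\ xy(x-1)(y-1)(x-y)\neq0\}$$
be the moduli space of five ordered points $0,1,\infty,x,y$ on $\PP^1$. Let $Y$
be the blow-up of $\PP^1\times\PP^1$ at $(0,0)$, $(1,1)$ and $(\infty,\infty)$.
The complement $Y\setminus U$ consists of ten curves. Set $\mu=2/5$. The
integrals
$$u(x,y)=\int\big(z(z-1)(z-x)(z-y)\big)^{-\mu}\,dz,$$
taken between the five points, span the three dimensional space of solutions of
Appell's system $F_1(\frac35;\frac25,\frac25;\frac65)$ (see \cite{Yoshida}).
Solved for the second derivatives, this system reads
\begin{equation}\label{E:Appell}
\left\{\begin{aligned}
u_{xy}&=\mu\,\frac{u_x-u_y}{x-y}\\
u_{xx}&=-\mu A(x,y)\,u_x+\mu B(x,y)\,u_y+\frac{6\,u}{25\,x(1-x)}\\
u_{yy}&=-\mu A(y,x)\,u_y+\mu B(y,x)\,u_x+\frac{6\,u}{25\,y(1-y)}
\end{aligned}\right.
\end{equation}
where
$$A(x,y)=\frac2x+\frac2{x-1}+\frac1{x-y},\qquad
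B(x,y)=\frac{y(y-1)}{x(x-1)(x-y)}.$$
We need the following result, which is the case of five equal weights in
\cite[\S\S10--12]{DM}; see also \cite{YY}.

\begin{thm}[Deligne-Mostow]\label{T:DM}
There are a cocompact arithmetic lattice $\Gamma\subset PU(2,1)$ and an
isomorphism $Y\simeq\Gamma\backslash\B$ such that $q:\B\to Y$ is unramified over
$U$ and ramified with index $5$ along each of the ten curves. The local inverses
of $q$ over $U$ are of the form $(u_0:u_1:u_2)$, where $u_0,u_1,u_2$ is a basis
of solutions of (\ref{E:Appell}).
\end{thm}

\subsection{The equation}

In $U$, the complex geodesics are thus the curves $\{u=0\}$, where $u$ is a non
zero solution of (\ref{E:Appell}). These curves are smooth. If one of them is
the graph of a function $y(x)$, then along it $u_y\neq0$ and
$$u_x=-y'u_y,\qquad y''u_y=-(u_{xx}+2y'u_{xy}+y'^2u_{yy}).$$
Substituting (\ref{E:Appell}) with $u=0$ and dividing by $\mu u_y$, we get
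\begin{equation*}
\begin{split}
\frac{y''}\mu={}&B(y,x)\,y'^3+\Big(A(y,x)+\frac2{x-y}\Big)y'^2\\
&-\Big(A(x,y)-\frac2{x-y}\Big)y'-B(x,y).
\end{split}
\end{equation*}
For $x=t$ this is equation (\ref{E:main}), which is therefore the geodesic
equation of $(Y,x)$ with $Y^\circ=U$.

The general fibres of $x$ are irreducible and $\Gamma$ is arithmetic. A direct
substitution shows that $y=1-t$ is a solution, so that $Y$ has an algebraic
geodesic. By Theorem \ref{T:Ball}, the set of solutions is strongly minimal,
geometrically trivial and not $\aleph_0$-categorical, and there are infinitely
many algebraic solutions. As seen in the proof of that theorem, they are
algebraic over $k=\mathbb Q(t)$.

\subsection{The algebraic relations}

The double transpositions of the four points $0,1,\infty,x$ induce the
involutions
$$y\mapsto\frac xy,\qquad y\mapsto\frac{y-x}{y-1},\qquad
y\mapsto\frac{x(y-1)}{y-x}$$
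of $Y$. With the identity, they form a group $V_4$ preserving $x$ and $U$. By
Theorem \ref{T:DM}, $\B$ is the universal covering of the orbifold obtained by
giving weight $5$ to the ten curves. So the elements of $V_4$ lift to
automorphisms of $\B$, which belong to $\Gamma_x$. In view of Proposition
\ref{P:ball}, the second assertion of Theorem \ref{T:Main} follows from the

\begin{lem}
We have $[\Gamma_x:\Gamma]=4$, and hence $Y_x=Y/V_4$.
\end{lem}

\begin{proof}
Set $e=[\Gamma_x:\Gamma]$; we have just seen that $e\ge4$. For
$c\neq0,1,\infty$, the fibre $C=x^{-1}(c)\simeq\PP^1$ meets $Y\setminus U$
transversely at the four points $y=0,1,c,\infty$. Hence $F=q^{-1}(C)$ is a
smooth curve, invariant under $\Gamma_x$. The fixed set in $\B$ of a non trivial
element of $\Gamma_x$ is empty, a point or a disc $\ell\cap\B$. After discarding
countably many $c$, we may thus assume that $\Gamma_x$ acts freely at the
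general point of each component of $F$. Then
$$C=\Gamma\backslash F\ \longrightarrow\ C'=\Gamma_x\backslash F$$
is a covering of orbifolds of degree $e$.

The orbifold $C$ has four cone points of order $5$, so $\chi(C)=-6/5$. The
orbifold $C'$ has genus $0$ and negative Euler characteristic, hence at least
three cone points. If it has exactly three, then $C\to C'$ is a covering of
$\PP^1$ of degree $e$ unramified outside three points, and $0,1,c,\infty$ lie
above these points. There are only finitely many such coverings, so this happens
for finitely many $c$, which we discard. Now $C'$ has at least four cone points,
and the order of one of them is a multiple of $5$. Therefore
$$-\chi(C')\ge-2+\frac12+\frac12+\frac12+\frac45=\frac3{10}
\qquad\text{and}\qquad e=\frac{\chi(C)}{\chi(C')}\le4.$$
\end{proof}

This completes the proof of Theorem \ref{T:Main}.

\begin{proof}[Proof of Corollary \ref{C:closure}]
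The elements of the differential closure have isolated types over $\C(t)$ (see
\cite{Marker}). By strong minimality, a formula over $\C(t)$ satisfied by a
transcendental solution is satisfied by all but finitely many solutions, and in
particular by an algebraic one. So the type of a transcendental solution is not
isolated.
\end{proof}

\section{Proof of Theorem \ref{T:Orders}}\label{S:orders}

A geometrically trivial strongly minimal set is orthogonal to the constants. If
it has order $1$, it is therefore $\aleph_0$-categorical by \cite{FM}. Order $2$
is Theorem \ref{T:Main}, and order $3$ is the main result of \cite{FS}. It
remains to construct an example of order $d+2$ for each $d\ge2$. We use the
quotients of the polydisc which also appear in \cite[\S5.4]{CLLPT}.

Let $\B$ be the unit disc, $D$ the product of $d$ copies of $\B$, and
$\Gamma\subset SU(1,1)^d$ a torsion free irreducible cocompact arithmetic
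lattice. Such lattices are provided by quaternion algebras (see \cite{Morris}).
Let $\Gamma$ act on $PSL(2,\C)$ through its first projection and set
$$W=\Gamma\backslash\{(b,a)\in D\times PSL(2,\C)\ ;\ a(0)=b_1\}.$$
Each coordinate $b_\alpha$ defines a holomorphic, hence algebraic, section of a
flat $\PP^1$-bundle over $Y$. It follows that $W$ is a smooth irreducible
algebraic subvariety, of dimension $d+2$, of the first flat
$PSL(2,\C)$-bundle. Let $\tau_c$ be the translation $z\mapsto z+c$. The local
flow
$$(b,a)\mapsto\big((a(c),b_2,\ldots,b_d),\ a\circ\tau_c\big)$$
defines a vector field $v_0$ on $W$. It is algebraic, being characterized by two
algebraic conditions: its projection to $Y$ is tangent to the first factor, and
$a^{-1}da$ takes the constant value $\partial_z$ on it.

Let $N=\C\times W$, with first coordinate $x$, and $v=\partial_x+v_0$. This is
an equation of order $d+2$. Let $B\subset SL(2,\C)$ be the stabilizer of $0$ and
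$H=\{\pm1\}\times B^{d-1}$, so that $G/H=PSL(2,\C)\times(\PP^1)^{d-1}$. The
morphism
$$\varphi\big(x,[b,a]\big)=\big[b,\ (a\circ\tau_{-x},b_2,\ldots,b_d)\big]$$
makes the equation transversely homogeneous over $Y$.

We check the assumptions of Corollary \ref{C:independence}. A subvariety of $Y$
containing the projection of a leaf contains some
$q(\B\times\{(b_2,\ldots,b_d)\})$, and this set is dense since $\Gamma$ is
irreducible. So all leaves have Zariski dense projection. Thus (a) holds and all
solutions are transcendental. A M\"obius transformation is determined by its
$2$-jet at $0$. The morphism sending a point of $W$ to the $2$-jet of the
projection of its trajectory is therefore injective, which gives (b). By Lemma
\ref{L:criterion}, $X$ is strongly minimal and geometrically trivial.

Choose $k_0$ such that $W\to Y$ and $v_0$ are defined over $k_0$. The Hecke
correspondences are exactly the images in $Y\times Y$ of the connected varieties
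equipped with two finite \'etale maps to $Y$. This countable family is stable
under $\operatorname{Aut}(\C/k_0)$, so each $T_s$ is defined over
$\overline{k_0}$ by Remark \ref{R:countable}.

Finally, embed the field of germs of meromorphic functions at $0$ into $\U$ over
$\C(t)$. Let $w(t)=(t,[b(t),a(t)])$ be a germ of solution, with projection $p$.
For $s=(s_1,\ldots,s_d)\in\Comm(\Gamma)\cap PU(1,1)^d$, the germ
$$w_s(t)=\big(t,[s\cdot b(t),\ s_1\circ a(t)]\big)$$
is again a solution, and its projection $p_s$ satisfies $(p,p_s)\in T_s$. Hence
$p_s$ and its derivatives are algebraic over $k(w)$, and so is $w_s$. As $p$ is
Zariski dense, $w_s$ determines $T_s$. There are infinitely many such $T_s$:
the group $\Comm(\Gamma)\cap PU(1,1)^d$ is dense, so it contains $\Gamma$ with
infinite index, while each $T_s$ accounts for finitely many cosets $\Gamma s$.
Thus infinitely many solutions are algebraic over $k(w)$, and $X$ is not
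$\aleph_0$-categorical. \qed

\end{document}
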